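\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\e}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\I}{\infty}
\newcommand{\la}{\lambda}
\newcommand{\V}{\mathcal{V}}
\newcommand{\lec}{\lesssim}
\newcommand{\LR}[1]{\langle #1\rangle}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sign}{sign}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\title[Soliton resolution for massless scalar fields]{Soliton resolution for one-dimensional\\ scalar fields with massless vacua}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the long-time behavior of all finite energy solutions of $\phi_{tt}-\phi_{xx}+W'(\phi)=0$ when the zeros of $W\ge0$ are degenerate, as for $W=|1-\phi^2|^q$ with $q>2$. Every solution splits into finitely many moving kinks and a remainder which tends to zero uniformly and carries its energy away at the speed of light. No smallness, symmetry, or spectral condition is imposed. We combine a virial inequality with the hyperbolic dynamics near the ground state of the focusing Klein-Gordon equation on the line, studied by Krieger, Nakanishi, and Schlag. That ground state enters because it is the tail of a kink, written in hyperbolic coordinates. The argument also shows that every kink with at least one degenerate end is asymptotically stable.
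\end{abstract}

\maketitle

\section{Introduction}

This paper is concerned with the behavior for large times of real solutions to the scalar field equation
\begin{equation}\label{eq:field}
\phi_{tt}-\phi_{xx}+W'(\phi)=0
\end{equation}
on the line. The potential $W\ge0$ is of class $C^2$, and $\sqrt W$ is not integrable on any half-line. Its zeros, the \emph{vacua}, form a nonempty set $\V$. We assume throughout that near each $a\in\V$
\begin{equation}\label{eq:W}
W(a+u)=|u|^{p+1}\omega(u),\qquad p=p(a)\ge1,
\end{equation}
with $\omega$ smooth and positive. The vacuum is \emph{massive} if $p=1$, and \emph{massless} if $p>1$. Data $\vec\phi=(\phi,\phi_t)$ of finite energy
\[
E=\int_{\R}\Big[\frac12(\phi_t^2+\phi_x^2)+W(\phi)\Big]\,dx
\]
generate a unique global bounded solution. It conserves $E$, and its limits $\phi(t,\pm\I)$ are vacua which do not depend on $t$.

A \emph{kink} is a strictly monotone solution of $(H')^2=2W(H)$ which joins two consecutive vacua, in either order. We normalize it so that $H(0)$ is their midpoint. For $|v|<1$ set
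\[
\gamma(v)=(1-v^2)^{-1/2},\qquad H_v(x)=H(\gamma(v)x),\qquad \vec H_v=(H_v,-vH_v').
\]
Then $H_v(x-vt)$ solves \eqref{eq:field} and has energy $\gamma(v)M(H)$, where $M(H)=\|H'\|_2^2$. Our main result is the soliton resolution conjecture for massless vacua. We write $\nabla=(\p_t,\p_x)$.

\begin{thm}\label{thm:main}
Suppose that all vacua are massless, and let $\phi$ be any finite energy solution of \eqref{eq:field}. Then there exist
\begin{itemize}
\item an integer $N\ge0$ and vacua $a_0,\dots,a_N$,
\item kinks $H^j$ with $H^j(-\I)=a_{j-1}$ and $H^j(+\I)=a_j$,
\item velocities $-1<v_1\le\dots\le v_N<1$,
\item $C^1$ functions $y_j$ with $\dot y_j(t)\to v_j$ and $y_{j+1}(t)-y_j(t)\to\I$ as $t\to\I$,
\end{itemize}
such that the remainder $r$ in
\begin{equation}\label{eq:dec}
\phi(t,x)=a_0+\sum_{j=1}^N\big[H^j_{v_j}(x-y_j(t))-a_{j-1}\big]+r(t,x)
\end{equation}
satisfies, as $t\to\I$ and for every $\la<1$,
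\begin{equation}\label{eq:rem}
\|r(t)\|_{L^\I(\R)}+\|\nabla r(t)\|_{L^2(|x|\le\la t)}+\|r_t(t)+\sign(x)\,r_x(t)\|_{L^2(\R)}\to0.
\end{equation}
Furthermore,
\begin{equation}\label{eq:Eid}
E=\sum_{j=1}^N\gamma(v_j)M(H^j)+\frac12\lim_{t\to\I}\|\nabla r(t)\|_2^2.
\end{equation}
\end{thm}

Examples are the $\phi^8$ potential $(1-\phi^2)^4$ and the degenerate double sine-Gordon potential $(1-\cos\phi)^2$. More generally, one can take $|1-\phi^2|^q$ or $|\sin\phi|^q$ with any real $q>2$.

Potentials such as $\phi^4(1-\phi^2)^2$ have vacua of both types. For these we can still describe the kink which borders on a massless end, again for data of any size.

\begin{thm}\label{thm:one}
Let $\phi$ be a finite energy solution for which $a=\phi(t,+\I)$ is massless and different from $\phi(t,-\I)$. Then there are a kink $H$ with $H(+\I)=a$, a velocity $|v|<1$, and a $C^1$ function $y$ with $\dot y(t)\to v$, such that
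\[
\vec\phi(t,\cdot+y(t))\to\vec H_v\quad\text{in } H^1_{\rm loc}\times L^2_{\rm loc}\quad\text{as }t\to\I.
\]
Given a kink $H^0$ and $|v_0|<1$, if $\delta=\|\vec\phi(0)-\vec H^0_{v_0}\|_{H^1\times L^2}$ is small enough, then $H=H^0$ and $|v-v_0|\lec\delta$.
\end{thm}

By reflection in $x$ and $t$, every kink with at least one massless end is therefore asymptotically stable in the sense of Kowalczyk, Martel, Mu\~noz, and Van Den Bosch \cite[Definition~1]{KMMV}. The degenerate case was left open in \cite[Remark~2.1]{KMMV}. Such kinks have algebraic tails and long-range interactions, see \cite{Chr}, \cite{Man}, and their translation mode lies at the edge of the continuous spectrum.

The condition $p>1$ in Theorem~\ref{thm:main} cannot be dropped. Indeed, $|\sin\phi|^q$ with $q=2$ gives the sine-Gordon equation, whose breathers violate the conclusion. Our results say nothing about the $\phi^4$ model, and they give no rate of convergence. Note also that $r$ does not approach a free wave unless its energy tends to zero, because nonconstant free waves on the line do not decay.

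For the potential $|\phi|^{p+1}$, which has no kinks, decay in $L^\I$ was proved on time average by Lindblad and Tao \cite{LT}, and without averaging by Wei and Yang \cite{WY}. In the presence of kinks, the results on convergence that we know of are perturbative or rely on integrability. Asymptotic stability of one kink between massive vacua is established under various spectral, symmetry, or decay assumptions in \cite{KMM}, \cite{KMMV}, \cite{CM}, \cite{CL}, and most recently in \cite{CDKP}, \cite{CLY}. Large solutions of the sine-Gordon equation are treated by inverse scattering in \cite{CLL}. Among other non-integrable equations, soliton resolution is known for radial energy-critical waves \cite{DKM}, \cite{JL}, and for the damped Klein-Gordon equation on the line \cite{CMY}.

Our rigidity step uses the setting of the work of Krieger, Nakanishi, and Schlag \cite{KNS} on
\begin{equation}\label{eq:NLKG}
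U_{ss}-U_{\xi\xi}+U=|U|^{p-1}U,
\end{equation}
which in turn builds on \cite{NakS}. They classify solutions by means of two mechanisms. A localized virial inequality excludes returning orbits (the one-pass theorem), and near the ground state $Q$ the dynamics is governed by the single negative eigenvalue of the linearized operator $L_+$. In Section~\ref{sec:virial} a virial inequality shows that no limit of late translates of $\phi$ can radiate. In Section~\ref{sec:rigid} we write such a limit in hyperbolic coordinates at spatial infinity. Near a massless vacuum, this turns \eqref{eq:field} into \eqref{eq:NLKG} with an additional term $-2U_s$, and it turns the tail of a kink into $Q$. The derivatives $\phi_t$ and $\phi_x$ become two decaying solutions of the linearized equation. Since $L_+$ has only one negative eigenvalue they must be proportional, and so the limit is a traveling wave. The term $-2U_s$ takes the place of the dispersive estimates of \cite{KNS}, which is why all $p>1$ are allowed.

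Several other ideas should be credited. The reduction of soliton resolution to the rigidity of nonradiative solutions is due to Duyckaerts, Kenig, and Merle \cite{DKM}. Time-periodic solutions with a massless vacuum were excluded by Coron \cite{Cor}. For an exact power, and with $t$ and $x$ interchanged, the passage from self-similar bounds to a traveling wave is the Liouville theorem of Merle and Zaag \cite{MZ1} for blowup solutions, and the link between their profiles and $Q$ appears in \cite{MZ2}. We give a different proof of that step, which covers \eqref{eq:W}. Virial corrections by $u^2$ are classical, cf.~\cite{LT}, \cite{KMM}. Virial weights which adapt to the solution were recently used for the Schr\"odinger equation by Yang \cite{Y}; ours are selected by a maximum principle.

\section{Localized energy vs.\ radiation}\label{sec:virial}

In this section we show that the energy of a solution has an asymptotic distribution in velocity, and that limits taken along a timelike ray do not radiate. Vacua of both types are allowed. We fix a solution of energy $0<E<\I$. Implicit constants may depend on $W$, $E$, and $\|\phi\|_\I$. We write $z=(t,x)$ and $\Box=\p_t^2-\p_x^2$.

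\subsection{Conservation laws and virial identities}

The densities
\[
e=\tfrac12(\phi_t^2+\phi_x^2)+W(\phi),\qquad m=-\phi_t\phi_x,\qquad \sigma=\tfrac12(\phi_t^2+\phi_x^2)-W(\phi)
\]
belong to $C(\R;L^1)$ and satisfy
\begin{equation}\label{eq:cons}
e_t+m_x=0,\qquad m_t+\sigma_x=0,\qquad |m|,|\sigma|\le e.
\end{equation}
In particular, energy propagates at speed at most one. A primitive $G$ of $\sqrt{2W}$ is a homeomorphism of $\R$, and one has the Bogomolny inequality
\begin{equation}\label{eq:Bog}
|\p_xG(\phi)|\le\gamma(v)(e-vm)\qquad(|v|<1).
\end{equation}
With $v=0$, this is the a priori bound which makes the local solutions given by d'Alembert's formula global. Since $\nabla\phi\in L^\I_tL^2_x$, the solution is uniformly H\"older continuous of order $\frac12$ on $\R^2$.

By \eqref{eq:cons} there is a function $\Psi\in C^1(\R^2)$ with
\[
\Psi_t=\int_x^\I m\,dx',\qquad \Psi_x=-\int_x^\I e\,dx'.
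\]
Both derivatives are bounded by $E$, and $\Psi_{xx}=e$, $\Psi_{tx}=-m$, $\Psi_{tt}=\sigma$. Hence $(\p_t+v\p_x)^2\Psi=T_v$, where
\begin{equation}\label{eq:Tv}
T_v:=\sigma-2vm+v^2e=\tfrac12(\phi_t+v\phi_x)^2+\tfrac12(\phi_x+v\phi_t)^2-(1-v^2)W(\phi).
\end{equation}
Let $a\in\V$ and $u=\phi-a$. From $\frac12\Box (u^2)=\phi_t^2-\phi_x^2-uW'(\phi)$ we obtain, for any $\theta$,
\begin{equation}\label{eq:vir}
\begin{split}
T_v-\tfrac\theta2(1-v^2)\Box(u^2)&=(\tfrac12-\theta)(\phi_t+v\phi_x)^2+(\tfrac12+\theta)(\phi_x+v\phi_t)^2\\
&\quad+(1-v^2)\big(\theta uW'(\phi)-W(\phi)\big).
\end{split}
\end{equation}

As $\phi$ is bounded, only finitely many vacua are relevant. By \eqref{eq:W} we can fix $0<\theta_0<\frac12$ and $\delta_0>0$ with the following properties. The intervals $|\phi-a|\le\delta_0$ around these vacua are disjoint, $W\simeq|u|^{p+1}$ on each of them, and $\theta_0uW'-W\gtrsim W$ on those for which $a$ is massless. Thus, for $|v|<1$ and massless $a$,
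\begin{equation}\label{eq:coer}
T_v-\tfrac{\theta_0}2(1-v^2)\Box(u^2)\ge c(v)\,e\qquad\text{where }|u|\le\delta_0,
\end{equation}
with $c(v)>0$ bounded below on compact subsets of $(-1,1)$.

Finally, there is $\e_0>0$ such that for every interval $I$ of length at least one,
\begin{equation}\label{eq:small}
\int_Ie(t,x)\,dx\le\e_0\implies \sup_I|\phi(t)-a|\le\delta_0\ \text{ for some }a\in\V.
\end{equation}
Indeed, $W(\phi)\le\e_0$ somewhere in $I$, and $G(\phi)$ varies by at most $\e_0$ on $I$.

\subsection{Convexity on large scales}

The density $T_v$ has no sign where $\phi$ is far from $\V$. We therefore use \eqref{eq:vir} only near points at which $\Psi$ can be touched from above by a flat parabola. Since $\Psi_{xx}=e$, there is little energy near such a point. Set $\vartheta=\frac{10}{11}$.

\begin{lem}\label{lem:convex}
For all $z,h\in\R^2$,
\begin{equation}\label{eq:convex}
\Psi(z+h)+\Psi(z-h)-2\Psi(z)\ge-C|h|^{\vartheta}.
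\end{equation}
\end{lem}

\begin{proof}
Since $\Psi_{xx}\ge0$, and $T_v\ge0$ for $|v|\ge1$, the function $\Psi$ is convex on every line that is not timelike. So we may take $z=0$ and $h=(R,vR)$ with $R>0$, $|v|<1$. Put
\[
D=\Psi(0)-\tfrac12\Psi(h)-\tfrac12\Psi(-h).
\]
Because $D\lec R$, it suffices to treat the case in which $D$ exceeds a large constant.

Let $\ell=D^{3/5}$, and let $\eta_\ell=\ell^{-2}\eta(\cdot/\ell)$, where $\eta\ge0$ is smooth, is supported in $[-1,1]^2$, and has integral one. Then $\Psi^\ell=\eta_\ell*\Psi$ differs from $\Psi$ by at most $2E\ell$. Let $\Lambda(t)$ be the affine function with $\Lambda(\pm R)=\Psi(\pm h)$, and consider
\[
F(t,x)=\Psi^\ell(t,x)-\Lambda(t)+\frac{D}{4R^2}\,t^2-\frac{E^2}{D}(x-vt)^2,\qquad |t|\le R.
\]
One has $F(0,0)\ge D-2E\ell$, whereas
\[
F(\pm R,x)\le2E\ell+\frac D4+\sup_y\Big(E|y|-\frac{E^2y^2}D\Big)=2E\ell+\frac D2.
\]
Also $F\to-\I$ as $|x|\to\I$. Hence $F$ attains its maximum at a point $z_*=(t_*,x_*)$ with $|t_*|<R$. Differentiating twice in the direction $(1,v)$ gives
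\begin{equation}\label{eq:max1}
(\eta_\ell*T_v)(z_*)\le-\frac D{2R^2}.
\end{equation}
Comparing $F(z_*)$ with $F(t_*,x_*\pm6\ell)$ and using $\Psi_{xx}=e$ gives
\[
\int\eta_\ell(z_*-z')\int(6\ell-|x-x'|)_+\,e(t',x)\,dx\,dz'\le\frac{72E^2\ell^2}D.
\]
So at some time $t'$ with $|t'-t_*|\le\ell$, the energy in $|x-x_*|\le4\ell$ is $O(\ell/D)$. By finite speed of propagation,
\begin{equation}\label{eq:max2}
\int_{|x-x_*|\le2\ell}e(t,x)\,dx\lec\frac\ell D\qquad(|t-t_*|\le\ell).
\end{equation}
For large $D$, \eqref{eq:small} and continuity provide one vacuum $a$ such that $u=\phi-a$ satisfies $|u|\le\delta_0$ on this rectangle. Now \eqref{eq:vir} with $\theta=\frac12$ yields
\[
T_v\ge(1-v^2)\big[\tfrac14\Box(u^2)+\tfrac12uW'(\phi)-W(\phi)\big].
\]
The first term contributes $O(\ell^{-2})$ to the left-hand side of \eqref{eq:max1}. If $a$ is massless, then $\frac12uW'-W\ge0$. If $a$ is massive, then $\frac12uW'-W=O(|u|^3)$. In that case \eqref{eq:max2} bounds the squared $H^1$ norm of $u(t)$ on $|x-x_*|\le2\ell$, so the contribution is $O(\ell^{-1}(\ell/D)^{3/2})$. Altogether,
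\[
DR^{-2}\lec\ell^{-2}+\ell^{1/2}D^{-3/2}=2D^{-6/5},
\]
that is, $D\lec R^{10/11}$.
\end{proof}

Since $\vartheta<1$, the errors can be summed over dyadic scales.

\begin{lem}\label{lem:blowdown}
Let $F$ be a Lipschitz function on $\R^2$ which satisfies \eqref{eq:convex}. Then $\la^{-1}F(\la\,\cdot)$ converges locally uniformly, as $\la\to\I$, to a convex function $F_\I$ which is positively homogeneous of degree one. For all $z,h\in\R^2$ and all integers $j\ge0$,
\begin{equation}\label{eq:mono}
F(z+h)-F(z)\le2^{-j}\big[F(z+2^jh)-F(z)\big]+C|h|^\vartheta.
\end{equation}
\end{lem}

\begin{proof}
The numbers $d_j=2^{-j}[F(z+2^jh)-F(z)]$ are bounded, and \eqref{eq:convex} gives
\[
d_{j+1}-d_j\ge-C2^{-j(1-\vartheta)}|h|^\vartheta.
\]
This proves \eqref{eq:mono} and shows that $d_j$ has a limit $F_\I(h)$. As $F$ is Lipschitz, the limit is independent of $z$ and locally uniform in $h$. It is Lipschitz and midpoint convex, hence convex. Therefore $F_\I(\la h)/\la$ is nondecreasing in $\la>0$. This quotient is invariant under $\la\mapsto2\la$, so it is constant. Convergence along all $\la\to\I$ follows on writing $\la=2^j\la'$ with $1\le\la'<2$.
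\end{proof}

\begin{cor}\label{cor:nu}
There is a measure $\nu\ge0$ on $[-1,1]$ of mass $E$ such that
\begin{equation}\label{eq:nu}
\lim_{t\to\I}\int f(x/t)\,e(t,x)\,dx=\int f\,d\nu
\end{equation}
for all bounded continuous $f$. Moreover, for $0<\e<1$,
\begin{equation}\label{eq:cone}
\limsup_{t\to\I}\int_{\pm x\ge(1-\e)t}\Big[\frac12(\phi_t\pm\phi_x)^2+W(\phi)\Big]dx\le2\e E.
\end{equation}
\end{cor}

\begin{proof}
For $f\in C_c^2$ the integral on the left of \eqref{eq:nu} equals $\int f''(y)\,t^{-1}\Psi(t,ty)\,dy$. So \eqref{eq:nu} holds for such $f$, with $\nu=\p_x^2\Psi_\I(1,\cdot)$. The energy in $|x|\ge(1+\e)t$ tends to zero, and the first assertion follows.

Next let $f\in C_c^\I$, let $f_1$ be a primitive of $f$, and put
\[
g_\la(\tau)=\int f_1(x/\la)\,e(\la\tau,x)\,dx.
\]
Then $g_\la(\tau)\to\int f_1(\tau y)\,d\nu(y)$ for $\tau>0$. By \eqref{eq:cons}, $g_\la'(\tau)=\int f(x/\la)\,m(\la\tau,x)\,dx$ and $|g_\la''|\le\|f'\|_\I E$. Hence the first derivatives converge as well. At $\tau=1$ this says that
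\[
\int f(x/t)\,m(t,x)\,dx\to\int yf(y)\,d\nu(y).
\]
The integrand in \eqref{eq:cone} is $e\mp m\ge0$. For the upper sign, choose $0\le f\le1$ equal to one on $[1-\e,2]$ and supported in $[1-2\e,3]$. Then $\int(1-y)f\,d\nu\le2\e E$. The lower sign is symmetric.
\end{proof}

\subsection{Absence of radiating limit orbits}

The next statement plays the part of the one-pass theorem. The slope of $\Psi$ along a ray is almost monotone, and so it settles down. After that, no definite amount of energy can leave the ray, or arrive at it, with nonzero relative speed.

\begin{prop}\label{prop:limit}
Let $z_n=(t_n,x_n)$ with $t_n\to\I$ and $x_n/t_n\to v\in(-1,1)$. Along a subsequence, $\phi_n=\phi(z_n+\cdot)$ converges locally uniformly on $\R^2$ to a finite energy solution $\tilde\phi$, and $\nabla\phi_n(0)\to\nabla\tilde\phi(0)$ in $L^2_{\rm loc}(\R)$. The energy density $\tilde e$ of the limit satisfies
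\begin{equation}\label{eq:norad}
\lim_{t\to\pm\I}\int_{|x-vt|\ge\e|t|}\tilde e(t,x)\,dx=0\qquad\text{for all }\e>0.
\end{equation}
\end{prop}

\begin{proof}
By compactness we may assume that $\phi_n\to\tilde\phi$ and $\Psi(z_n+\cdot)-\Psi(z_n)\to\tilde\Psi$ locally uniformly, and that $\nabla\phi_n(0)$ converges weakly in $L^2$. Passing to the limit in d'Alembert's formula shows that $\tilde\phi$ is a finite energy solution, and that $\nabla\phi_n(t)\rightharpoonup\nabla\tilde\phi(t)$ for each $t$. The function $\tilde\Psi$ is Lipschitz and satisfies \eqref{eq:convex}.

Let $h=\la(1,v)$ with $\la>0$. Letting $j\to\I$ in \eqref{eq:mono} for $\Psi$ at $z_n$, and then $n\to\I$, gives
\[
\tilde\Psi(h)\le\Psi_\I(h)+C|h|^\vartheta.
\]
Now apply \eqref{eq:mono} to $-h$, with $j=j_n$ chosen so that $t_n/4\le2^j\la\le t_n/2$. By Lemma~\ref{lem:blowdown},
\[
\Psi(z_n-2^jh)-\Psi(z_n)=-2^j\Psi_\I(h)+o(t_n).
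\]
Therefore $\tilde\Psi(-h)\le-\Psi_\I(h)+C|h|^\vartheta$. We add the two bounds, divide by $\la$, and let $\la\to\I$. The result is
\[
\tilde\Psi_\I(h)+\tilde\Psi_\I(-h)\le0\qquad\text{for all }h\in\R(1,v).
\]
Since $\tilde\Psi_\I$ is subadditive, it follows that $\tilde\Psi_\I(z+h)=\tilde\Psi_\I(z)+\tilde\Psi_\I(h)$ for these $h$ and all $z$. By homogeneity, $\tilde\Psi_\I$ is linear on each side of the line $x=vt$. Consequently, for $f\in C_c^2(\R\setminus\{v\})$,
\begin{equation}\label{eq:norad2}
\lim_{n\to\I}\int f(x/t)\,e(t_n+t,x_n+x)\,dx=\int f''(y)\,\frac{\tilde\Psi(t,ty)}{|t|}\,dy\longrightarrow0
\end{equation}
as $t\to\pm\I$. Weak lower semicontinuity gives \eqref{eq:norad} in the region $|x|\le2|t|$, and finite speed of propagation gives it outside.

It remains to prove strong convergence. The functions $d_n^\pm=(\p_t\pm\p_x)(\phi_n-\tilde\phi)$ satisfy
\[
(\p_t\mp\p_x)d_n^\pm=W'(\tilde\phi)-W'(\phi_n)\to0
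\]
locally uniformly. Thus, for every bounded interval $I$ and every $t$,
\[
\limsup_n\|d_n^\pm(0)\|_{L^2(I)}=\limsup_n\|d_n^\pm(t)\|_{L^2(I\mp t)}.
\]
Because $|v|\ne1$, the right-hand side tends to zero as $t\to\I$, by \eqref{eq:norad} and \eqref{eq:norad2}.
\end{proof}

\section{Hyperbolic dynamics near a massless vacuum}\label{sec:rigid}

We now classify the limits obtained in Proposition~\ref{prop:limit}. It is enough to know that there is no radiation on one side, provided the vacuum on that side is massless.

\begin{prop}[Rigidity]\label{prop:rigid}
Let $\phi$ be a finite energy solution for which $a=\phi(t,+\I)$ is massless. Suppose that for some $|v|<1$,
\begin{equation}\label{eq:hyp}
\lim_{t\to\pm\I}\int_{x\ge vt+\e|t|}e(t,x)\,dx=0\qquad\text{for all }\e>0.
\end{equation}
Then either $\phi\equiv a$, or $\phi=H_v(x-vt-x_0)$ for a kink $H$ and some $x_0\in\R$.
\end{prop}

The proof occupies the next four subsections, in which constants may also depend on $v$. We set
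\[
u=\phi-a,\qquad p=p(a)>1,\qquad\beta=\frac{p-1}2,\qquad k=\frac{p+1}2=\beta+1.
\]

\subsection{Decay estimates}

A second use of the virial identity shows that $u$ decays at least as fast as the tail of a kink.

\begin{lem}\label{lem:decay}
There is $R_1>0$ such that $u$ is of class $C^2$ in $\Omega=\{x>\max(|t|,R_1)\}$, and
\begin{equation}\label{eq:decay}
|\nabla^ju(t,x)|\lec x^{-j-1/\beta}\quad\text{in }\Omega,\qquad j=0,1,2.
\end{equation}
\end{lem}

\begin{proof}
Fix $\e>0$ with $8\e\le c(v)$ and $4\e\le1-|v|$. Put
\[
y=x-vt,\qquad\varrho(t)=(R^2+\e^2t^2)^{1/2}.
\]
There is $R_0\ge1$ such that for $R\ge R_0$ the energy in $y\ge\varrho(t)$ is at most $\e_0$ at all times. This follows from \eqref{eq:hyp} for large $|t|$, and from $e\in C(\R;L^1)$ for bounded $t$. By \eqref{eq:small}, $|u|\le\delta_0$ in that region.

Fix an integer $n$ with $(n-2)k\ge n$. Let $\chi$ increase from $0$ to $1$, with $\chi'=\zeta^n$ and $0\le\zeta\in C_c^\I((1,2))$. Define
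\[
P(t)=\int\chi(y/\varrho)(m-ve)\,dx,\qquad J(t)=\int\chi(y/\varrho)\,e\,dx,\qquad g=\varrho^{-1}\chi'(y/\varrho).
\]
Both $P$ and $J$ tend to zero as $t\to\pm\I$. By \eqref{eq:cons}, $|\dot J|\lec\int ge\,dx$. On the support of $g$ one has $|y\dot\varrho/\varrho|\le2\e$, so \eqref{eq:coer} gives
\begin{equation}\label{eq:Pdot}
\begin{split}
\dot P&=\int g\Big[T_v-\frac{y\dot\varrho}\varrho(m-ve)\Big]dx\\
&\ge\frac{c(v)}2\int ge\,dx+\frac{\theta_0}2(1-v^2)\int g\,\Box(u^2)\,dx.
\end{split}
\end{equation}
Integrate over $|t|\le T$ and move $\Box$ onto $g$. The boundary terms are bounded by
\[
\int(2g|uu_t|+|g_t|u^2)\,dx\lec\varrho(T)^{-1/2}.
\]
Since $|\dot\varrho|\le1$ and $|\ddot\varrho|\le1/\varrho$, we have $|\Box g|\lec\varrho^{-3}\zeta^{n-2}(y/\varrho)$. Young's inequality, the choice of $n$, and $|u|^{2k}\lec e$ now yield, for any $\delta>0$,
\[
|\Box g|\,u^2\le\delta\,ge+C_\delta\,\varrho^{-3-2/\beta}\,\mathbf 1_{\{\varrho\le y\le2\varrho\}}.
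\]
Taking $\delta$ small and letting $T\to\I$, we infer from \eqref{eq:Pdot} that
\[
\sup_tJ(t)\lec\iint ge\,dx\,dt\lec\int\varrho^{-2-2/\beta}\,dt\lec R^{-1-2/\beta}\qquad(R\ge R_0).
\]

Let $R_1=4R_0/(1-|v|)$ and $(t,x)\in\Omega$. Then $y\ge(1-|v|)x\ge4\e|t|$. The choice $R=y/4\ge R_0$ gives $2\varrho(t)\le y$. Hence, by \eqref{eq:Bog},
\begin{equation}\label{eq:tail}
|u(t,x)|^{\beta+2}\simeq|G(\phi(t,x))-G(a)|\le\int_x^\I e(t,x')\,dx'\lec x^{-1-2/\beta}.
\end{equation}
This is \eqref{eq:decay} for $j=0$. It implies $|W'(\phi)|\lec x^{-2-1/\beta}$ and $|W''(\phi)|\lec x^{-2}$ in $\Omega$.

Next, integrate $(\p_x\pm\p_t)(u_x\mp u_t)=W'(\phi)$ along the rays $(t\pm\tau,x+\tau)$, $\tau\ge0$, which stay in $\Omega$. The term at the far end tends to zero in $L^2_x$, by \eqref{eq:tail}. Therefore
\[
(u_x\mp u_t)(t,x)=-\int_0^\I W'(\phi(t\pm\tau,x+\tau))\,d\tau\qquad\text{in }\Omega.
\]
This shows that $u\in C^1(\Omega)$ and gives the case $j=1$. Differentiating under the integral sign gives $u\in C^2(\Omega)$ and the case $j=2$.
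\end{proof}

\subsection{Passing to the focusing Klein-Gordon equation}

In the wedge $x>|t|$ we introduce
\begin{equation}\label{eq:coord}
x=e^{\beta s}\cosh(\beta\xi),\qquad t=e^{\beta s}\sinh(\beta\xi),\qquad u=c_0e^{-s}U(s,\xi),
\end{equation}
where $c_0>0$ is defined by $(p+1)\omega(0)\beta^2c_0^{p-1}=1$. Then
\[
\p_s=\beta(t\p_t+x\p_x),\qquad\p_\xi=\beta(x\p_t+t\p_x),\qquad\p_s^2-\p_\xi^2=-\beta^2e^{2\beta s}\,\Box.
\]
For $s$ larger than some $s_0$, Lemma~\ref{lem:decay} says that
\begin{equation}\label{eq:Ubd}
|\p_{s,\xi}^jU|\lec e^{-|\xi|},\qquad j=0,1,2.
\end{equation}
By \eqref{eq:W}, equation \eqref{eq:field} becomes
\begin{equation}\label{eq:U}
U_{ss}-2U_s-U_{\xi\xi}+U=|U|^{p-1}U\,\big(1+O(e^{-s})\big).
\end{equation}
The nonlinearity is now focusing, because the evolution variable $s$ runs in a spacelike direction.

We recall the standard facts on the ground state, cf.~\cite{KNS}. The $H^1$ solutions of $-U''+U=|U|^{p-1}U$ are $0$ and $\pm Q(\cdot-\xi_0)$, where
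\[
Q(\xi)=k^{\frac1{p-1}}\cosh^{-1/\beta}(\beta\xi).
\]
Under \eqref{eq:coord}, $Q$ corresponds to a multiple of $x^{-1/\beta}$. The operator $L_+=-\p_\xi^2+1-pQ^{p-1}$ satisfies
\[
L_+Q^k=(1-k^2)Q^k,\qquad L_+Q'=0.
\]
Since $Q'$ has exactly one zero, Sturm's theorem shows that the negative spectrum of $L_+$ consists of the simple eigenvalue $1-k^2$. This holds for every $p>1$.

\begin{lem}\label{lem:toQ}
Every sequence $s_n\to\I$ has a subsequence along which $U(s_n+s,\xi)$ converges, uniformly for $(s,\xi)\in[0,1]\times\R$, to $0$ or to one of the functions $\pm Q(\xi-\xi_0)$.
\end{lem}

\begin{proof}
By \eqref{eq:Ubd} and \eqref{eq:U}, the energy
\[
\mathcal E(s)=\int\Big[\frac12(U_s^2+U_\xi^2+U^2)-\frac{|U|^{p+1}}{p+1}\Big]d\xi
\]
is bounded and satisfies $\mathcal E'=2\|U_s\|_2^2+O(e^{-s})$. Hence $\int^\I\|U_s\|_2^2\,ds<\I$. The translates $U(s_n+\cdot,\cdot)$ are precompact for uniform convergence on $[0,1]\times\R$, again by \eqref{eq:Ubd}. Any limit is independent of $s$, belongs to $H^1$, and solves the static equation.
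\end{proof}

\subsection{Ejection for the linearized equation}

The stable manifold of $Q$ is one-dimensional. We use this fact in its linearized form: a nonzero solution of the linearized equation which starts orthogonal to the negative eigenfunction cannot decay as fast as $\nabla\phi$ does.

\begin{lem}\label{lem:eject}
There are a unit vector $\mathbf n\in\R^2$ and a number $s_1$ such that $\mathbf n\cdot\nabla\phi=0$ in the region $s\ge s_1$.
\end{lem}

\begin{proof}
Fix $\mu$ with $1<\mu<k$. For a unit vector $\mathbf n$, put
\[
Z(s,\xi)=e^{\mu s}\,(\mathbf n\cdot\nabla\phi)(t,x).
\]
By Lemma~\ref{lem:decay}, $Z$ is of class $C^1$ for $s>s_0$, and
\begin{equation}\label{eq:Zbd}
|Z|+|Z_s|+|Z_\xi|\lec e^{-(k-\mu)s}e^{-k|\xi|}.
\end{equation}
Differentiating \eqref{eq:field}, we see that $Z$ is an energy class solution of
\begin{equation}\label{eq:Z}
Z_{ss}-2\mu Z_s-Z_{\xi\xi}+\mu^2Z=VZ,
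\end{equation}
where
\[
V=\beta^2e^{2\beta s}W''(\phi)=p|U|^{p-1}\big(1+O(e^{-s})\big).
\]
As $V$ need not be differentiable, we average it and set
\[
\bar V(s)=\int_s^{s+1}V(s')\,ds',\qquad A(s)=-\p_\xi^2+\mu^2-\bar V(s).
\]
Lemma~\ref{lem:toQ} implies that
\begin{equation}\label{eq:slow}
\|V(s)-\bar V(s)\|_\I+\|\p_s\bar V(s)\|_\I\to0\qquad(s\to\I).
\end{equation}
It also implies that $A(s)$ differs by $o(1)$ in operator norm from $-\p_\xi^2+\mu^2$ or from a translate of $L_++\mu^2-1$. The spectrum of the latter consists of the simple eigenvalue $\mu^2-k^2<0$ and a subset of $[\mu^2-1,\I)$. So there is $\kappa>0$ such that, for large $s$, the operator $A(s)$ has no spectrum in $(-\kappa,\kappa)$, and its negative subspace has dimension at most one.

With a small constant $\delta>0$, define
\[
\mathcal G(s)=\tfrac12\|Z_s\|_2^2+\tfrac12\LR{AZ|Z}-\delta\LR{Z_s|A^{-1}Z}.
\]
From \eqref{eq:Z} and \eqref{eq:slow},
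\begin{align*}
\mathcal G'&=2\mu\|Z_s\|_2^2+\delta\|Z\|_2^2-2\mu\delta\LR{Z_s|A^{-1}Z}-\delta\LR{Z_s|A^{-1}Z_s}\\
&\quad+o(1)\big(\|Z\|_2^2+\|Z_s\|_2^2\big),
\end{align*}
where $o(1)$ is uniform in $\mathbf n$. Since $\|A^{-1}\|\le1/\kappa$, we can choose first $\delta\le\kappa^{3/2}$ and then $s_1$, both independent of $\mathbf n$, so that
\begin{equation}\label{eq:Gdot}
\mathcal G'(s)\ge\|Z_s\|_2^2+\tfrac\delta2\|Z\|_2^2\qquad(s\ge s_1).
\end{equation}

Now $Z(s_1)$ depends linearly on $\mathbf n\in\R^2$. We may therefore pick the unit vector $\mathbf n$ so that $Z(s_1)$ is orthogonal to the negative subspace of $A(s_1)$. Then, at $s=s_1$,
\[
\mathcal G\ge\tfrac12\|Z_s\|_2^2+\tfrac\kappa2\|Z\|_2^2-\tfrac\delta\kappa\|Z_s\|_2\|Z\|_2\ge0.
\]
On the other hand, $\mathcal G(s)\to0$ as $s\to\I$, by \eqref{eq:Zbd}. In view of \eqref{eq:Gdot}, $Z$ vanishes for $s\ge s_1$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:rigid}}

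Let $\psi=\mathbf n\cdot\nabla\phi\in L^2_{\rm loc}(\R^2)$, with $\mathbf n$ from Lemma~\ref{lem:eject}. In the null coordinates $x_\pm=x\pm t$ one has
\[
4\p_{x_+}\p_{x_-}\psi=W''(\phi)\psi,
\]
and $\psi=0$ where $x_\pm>0$ and $x_+x_-\ge e^{2\beta s_1}$. Thus in each quadrant $\{x_+,x_->\delta\}$, $\delta>0$, the support of $\psi$ is bounded, and
\[
\psi(x_+,x_-)=\frac14\int_{x_+}^\I\int_{x_-}^\I W''(\phi)\,\psi .
\]
Since $W''(\phi)$ is bounded, iteration of this Volterra equation gives $\psi=0$. Hence $\mathbf n\cdot\nabla\phi=0$ in the whole wedge $x>|t|$.

The hypothesis \eqref{eq:hyp} is invariant under translations. So for each integer $l$ there is a unit vector $\mathbf n_l$ with $\mathbf n_l\cdot\nabla\phi=0$ in $x>|t|-l$. Any limit point $\mathbf n$ of these vectors as $l\to\I$ satisfies $\mathbf n\cdot\nabla\phi=0$ on $\R^2$.

If $\phi_x\equiv0$, then $\phi\equiv a$. Otherwise $\phi=f(x-wt)$ for some $w\in\R$ and a nonconstant $f$ with $(1-w^2)f''=W'(f)$. Then $(1-w^2)(f')^2-2W(f)$ is constant, and it vanishes because it is integrable. As $\V$ is discrete, this forces $|w|<1$, and $f$ is a translate of $H_w$ for some kink $H$. Finally, \eqref{eq:hyp} excludes $w>v$ as $t\to\I$, and $w<v$ as $t\to-\I$. \qed

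\subsection{Proof of Theorems~\ref{thm:main} and \ref{thm:one}}

We may assume $E>0$. Suppose that $t_n\to\I$ and $\inf_n\dist(\phi(t_n,x_n),\V)>0$. By H\"older continuity, the integral of $W(\phi(t_n))$ over $|x-x_n|\le1$ is bounded below. So $\limsup|x_n|/t_n<1$ by \eqref{eq:cone}, and Proposition~\ref{prop:limit} applies to a subsequence. The limit is not a vacuum. If its right end is massless, Proposition~\ref{prop:rigid} gives
\begin{equation}\label{eq:tokink}
\phi(t_n+t,x_n+x)\to H_v(x-vt-x_0),\qquad v=\lim x_n/t_n,
\end{equation}
in the sense of Proposition~\ref{prop:limit}. By \eqref{eq:nu}, $\nu(\{v\})\ge M(H)$. Since $\phi$ is bounded and $\nu$ is finite, only finitely many pairs $(H,v)$ can occur.

Let $B$ be the set of midpoints of consecutive vacua, and consider the compact sets
\[
X(t)=\{x\mid\phi(t,x)\in B\}.
\]
If $x_n\in X(t_n)$, then $x_0=0$ in \eqref{eq:tokink}.

Assume now that all vacua are massless, so that \eqref{eq:tokink} is always available.

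\medskip\noindent\emph{Step 1: the trajectories.}
By \eqref{eq:tokink}, for large $t$ each $x\in X(t)$ carries a label $(H,v)$ from our finite set such that, for every fixed $R$,
\begin{equation}\label{eq:label}
|x/t-v|+\sup_{|\tau|\le1,\ |y|\le R}\big|\phi(t+\tau,x+y)-H_v(y-v\tau)\big|\to0
\end{equation}
as $t\to\I$, uniformly in $x\in X(t)$. The label is unique for large $t$.

The function $H$ is strictly monotone, and the closure of its range meets $B$ only in $H(0)$. Hence for $R\ge2$, $|\tau|\le1$, and large $t$, the set $X(t+\tau)\cap[x-R,x+R]$ is nonempty and lies within $o(1)$ of $x+v\tau$. Its points carry the same label as $x$.

Taking $\tau=0$, we see that $X(t)$ consists of finitely many clusters, whose diameters tend to zero and whose mutual distances tend to infinity. Taking $|\tau|\le1$, and also exchanging $t$ with $t+\tau$, we obtain a bijection between the clusters at these two times which preserves order and labels. Therefore the number $N$ of clusters and their labels $(H^j,v_j)$ are eventually constant.

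The leftmost point $y_j(t)$ of the $j$th cluster satisfies
\begin{equation}\label{eq:yj}
y_j(t)/t\to v_j,\qquad\sup_{|\tau|\le1}|y_j(t+\tau)-y_j(t)-v_j\tau|\to0.
\end{equation}
In particular $v_1\le\dots\le v_N$. Interpolating $y_j$ linearly between integer times and mollifying changes it by $o(1)$, and produces a $C^1$ function with $\dot y_j\to v_j$. All subsequential limits along $y_j$ have been identified, so
\begin{equation}\label{eq:loc}
\vec\phi(t,\cdot+y_j(t))\to\vec H^j_{v_j}\qquad\text{in }H^1_{\rm loc}\times L^2_{\rm loc}.
\end{equation}

\medskip\noindent\emph{Step 2: uniform convergence.}
Let $O_R(t)$ be the set of $x$ with $|x-y_j(t)|\ge R$ for all $j$. Then
\begin{equation}\label{eq:gap}
\lim_{R\to\I}\limsup_{t\to\I}\sup_{x\in O_R(t)}\dist(\phi(t,x),\V)=0.
\end{equation}
Otherwise \eqref{eq:tokink} would hold along points with $\dist(x_n,X(t_n))\to\I$. This is impossible, since the limiting kink crosses a level in $B$.

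By continuity, for large $R$ and $t$ the function $\phi(t)$ stays close to a single vacuum on each component of $O_R(t)$. By \eqref{eq:loc}, that vacuum is the corresponding end of each adjacent kink. So the kinks form a chain from $a_0=\phi(t,-\I)$ to $a_N=\phi(t,+\I)$. With $r$ defined by \eqref{eq:dec}, we conclude from \eqref{eq:loc} and \eqref{eq:gap} that $\|r(t)\|_\I\to0$.

\medskip\noindent\emph{Step 3: convergence of the energy.}
Set
\[
\nu_0=\nu-\sum_j\gamma(v_j)M(H^j)\,\delta_{v_j}.
\]
By \eqref{eq:nu} and \eqref{eq:loc}, for bounded continuous $f$,
\begin{equation}\label{eq:nu0}
\lim_{R\to\I}\lim_{t\to\I}\int_{O_R(t)}f(x/t)\,e(t,x)\,dx=\int f\,d\nu_0.
\end{equation}
Thus $\nu_0\ge0$. We claim that $\nu_0$ vanishes on $(-1,1)$.

Let $\Theta$ be a smooth function with $\Theta(\phi)=(\phi-a)^2$ for $|\phi-a|\le\delta_0$ and each relevant vacuum $a$. Put
\[
S=T_{x/t}-\frac{\theta_0}2\Big(1-\frac{x^2}{t^2}\Big)\Box\,\Theta(\phi),
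\]
and note that $\Box\,\Theta(\phi)=\Theta''(\phi)(\phi_t^2-\phi_x^2)-\Theta'(\phi)W'(\phi)$. Take $0\le f\in C_c^\I((-1,1))$ and $0\le g\in C_c^\I((1,2))$ with $\int g=1$. Then
\begin{equation}\label{eq:avg}
\lim_{\la\to\I}\frac1\la\iint g(t/\la)f(x/t)\,S\,dx\,dt=0.
\end{equation}
Indeed, the term with $\Theta$ is $O(1/\la)$ after integration by parts. The term with $T_{x/t}$ is the pairing of $t^{-2}g(t)f(x/t)$ with
\[
(t^2\p_t^2+2tx\,\p_t\p_x+x^2\p_x^2)\big[\la^{-1}\Psi(\la t,\la x)\big].
\]
This distribution tends to zero, by Lemma~\ref{lem:blowdown} and Euler's identity for $\Psi_\I$.

For large $R$ and $t$, \eqref{eq:gap} and \eqref{eq:coer} give $f(x/t)S\ge c_ff(x/t)\,e$ on $O_R(t)$, with $c_f>0$ independent of $R$ and $t$. For an exact kink $H_v(x-vt)$, one has $T_v=0$ and $\Box\,\Theta=-(1-v^2)\p_x^2\Theta$. Since $H'$ vanishes at infinity, \eqref{eq:yj} and \eqref{eq:loc} show that
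\[
\lim_{R\to\I}\lim_{t\to\I}\int_{|x-y_j(t)|\le R}f(x/t)\,S\,dx=0.
\]
Together with \eqref{eq:nu0}, this yields
\[
\liminf_{t\to\I}\int f(x/t)\,S\,dx\ge c_f\int f\,d\nu_0.
\]
The claim now follows from \eqref{eq:avg}.

Fix $\la\in(0,1)$ larger than all $|v_j|$. By \eqref{eq:loc}, \eqref{eq:nu0}, and the claim,
\[
\|\nabla r(t)\|_{L^2(|x|\le\la t)}\to0,\qquad\int_{|x|\le\la t}e\,dx\to\sum_j\gamma(v_j)M(H^j).
\]
In the region $|x|\ge\la t$ one has $\nabla(\phi-r)\to0$ in $L^2$. So \eqref{eq:cone} gives
\[
\limsup_{t\to\I}\int_{|x|\ge\la t}\Big[\frac12\big(r_t+\sign(x)r_x\big)^2+W(\phi)\Big]dx\le4(1-\la)E.
\]
Letting $\la\to1$, we obtain \eqref{eq:rem} and \eqref{eq:Eid}. This proves Theorem~\ref{thm:main}.

\medskip
We turn to Theorem~\ref{thm:one}. Here $X(t)$ is nonempty, because $\phi(t)$ joins different vacua. Let $y(t)=\max X(t)$. For $x\ge y(t)$, the value $\phi(t,x)$ lies in the closure of the component of $\R\setminus B$ which contains $a$, and that interval contains no other vacuum. So every limit along $(t_n,y(t_n))$ has the massless right end $a$. Hence \eqref{eq:tokink} holds for these limits, and \eqref{eq:label} holds at $x=y(t)$.

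It follows that $y(t+\tau)\ge y(t)-2$ for $|\tau|\le1$ and large $t$. Exchanging the two times gives $|y(t+\tau)-y(t)|\le2$. As in Step~1, the label $(H,v)$ of $y(t)$ is then eventually constant, and \eqref{eq:yj} and \eqref{eq:loc} hold for $y$. This is the first assertion.

For the second, consider the conserved quantity
\[
K=\gamma(v_0)\int(e-v_0m)\,dx.
\]
By \eqref{eq:Bog}, its minimum over $\vec H^0_{v_0}+H^1\times L^2$ is $M(H^0)$, attained at $\vec H^0_{v_0}$. Thus $K\le M(H^0)+C\delta^2$. If $H\ne H^0$, then $H$ is the kink which approaches $a$ from the other side. In that case the range of $\phi(t)$ contains that of $H^0$, and in the limit also that of $H$. So \eqref{eq:Bog} gives $K\ge M(H^0)+M(H)$, which is false for small $\delta$. Therefore $H=H^0$. Since $e-v_0m\ge0$, the local convergence now implies
\[
\gamma(v_0)\gamma(v)(1-vv_0)\,M(H^0)\le K\le M(H^0)+C\delta^2.
\]
The factor on the left is $\cosh(\operatorname{artanh}v-\operatorname{artanh}v_0)$, and hence $|v-v_0|\lec\delta$. \qed

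\end{document}
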